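\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{contribution}{Contribution}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\be}{\mathbf E}
\newcommand{\bp}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cb}{\mathcal B}
\newcommand{\cn}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ct}{\mathcal T}
\newcommand{\cu}{\mathcal U}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cat}{\operatorname{Cat}}
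\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\title{The largest eigenvalue of random band matrices\\ in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider complex Gaussian block band matrices in dimensions $d=2,3$, when the bandwidth is any power of the system size below the threshold for Tracy--Widom statistics. We determine the tail of the density of states beyond the spectral edge, with a sharp constant given by a Gagliardo--Nirenberg inequality. We then prove that the largest eigenvalue has Gumbel fluctuations and that its eigenvector is localized. The proofs rest on a Feynman--Kac representation of moments in terms of the triple intersections of a tree-indexed random walk.
\end{abstract}

\section{Introduction}

Random band matrices interpolate between Wigner matrices and random Schr\"odinger operators. We study the block version of the model, used for instance in \cite{DYYY}. Let $d\in\{2,3\}$, and fix a symmetric probability $s$ on $\Z^d$ with $s(0)>0$ and covariance $\sigma^2\mathrm{Id}$, whose support is finite and generates $\Z^d$. Cut the discrete torus of side $WL$ into cubic blocks of $M=W^d$ sites, indexed by $\T_L=(\Z/L\Z)^d$, and let $a_x$ be the block of the site $x$. Our matrix $H$ is the centered Gaussian Hermitian matrix of size $N=ML^d$ such that
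\begin{equation}\label{eq:model}
\be[H_{xy}H_{x'y'}]=M^{-1}s(a_x-a_y)\,\one_{\{x=y',\,y=x'\}}.
\end{equation}
Its eigenvalues $\lambda_1\ge\dots\ge\lambda_N$ follow the semicircle law on $[-2,2]$ as $W\to\infty$.

The edge of the spectrum undergoes a transition at $W=(WL)^{1-d/6}$, that is, when $L$ crosses $\xi=M^{1/(6-d)}$. For $d=1$ this was predicted by Silvestrov \cite{Si} and proved, for unimodular entries, by Sodin \cite{So}. Wide bands are now well understood: see \cite{LZ1,So} for Tracy--Widom limits, and Yang and Yin \cite{YY} for delocalization in dimensions one and two.

For narrow bands one expects an extreme value law. Sodin pointed out that his upper bound on the tail of the density of states was too weak to identify such a law, and he asked for an extension of the theory to higher dimensions. Liu and Zou \cite{LZ1} treated narrow bands with unimodular entries for $d<4$. They proved that rescaled Chebyshev moments factorize, and obtained upper tail bounds with unspecified constants. The Gumbel law is supported in \cite{LZ2} by a formal argument and by one-dimensional simulations. The recent Poisson limit of Fan and Zou \cite{FZ} concerns the bulk in dimension one.

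We work in the narrow band regime: for some fixed $\delta>0$,
\begin{equation}\label{eq:regime}
\xi^{1+\delta}\le L\le \xi^{1/\delta},\qquad W\to\infty.
\end{equation}
This covers $W=(WL)^{\tau}$ for every $0<\tau<1-d/6$. Let $Q$ be the positive radial decaying solution of $-\Delta Q+Q=Q^2$ on $\R^d$, and set
\begin{equation}\label{eq:constants}
\beta=\frac{6-d}{4},\qquad q=\int_{\R^d}Q^2,\qquad c_*=\frac{2q}{\beta}\Big(\frac\sigma2\Big)^d,\qquad I(x)=c_*x^\beta .
\end{equation}
Our first result is stated precisely in Theorem \ref{thm:dos}.

\begin{contribution}\label{c1}
Assume \eqref{eq:regime}, and let $M\ep^\beta$ be of order $\log W$. Then
\[
\be\,\#\{i:\lambda_i>2+\ep\}=(L/\xi)^d\exp\big(-(c_*+o(1))M\ep^{\beta}\big).
\]
\end{contribution}

This is the range of energies where $\lambda_1$ lies. Define
\begin{equation}\label{eq:scales}
\Lambda=d\log(L/\xi),\qquad \ep_*=\Big(\frac{\Lambda}{c_*M}\Big)^{1/\beta},\qquad \theta_*=\frac{\beta\Lambda}{\ep_*}.
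\end{equation}
Our main result is the following (see Theorem \ref{thm:gumbel}).

\begin{contribution}\label{c2}
Assume \eqref{eq:regime}.

(i) There is a deterministic $E_*=2+(1+o(1))\ep_*$ such that $\theta_*(\lambda_1-E_*)$ converges in law to the standard Gumbel distribution.

(ii) For every $\alpha>0$, with probability tending to one, all but $o(1)$ of the mass of the top eigenvector lies in a single cube of side $W^{6/(6-d)+\alpha}$ sites.
\end{contribution}

\begin{remark}
For $d=2$ we get $\lambda_1-2\sim 2\Lambda/(\sigma^2qW^2)$ and localization on the scale $W^{3/2+o(1)}$. For $d=3$ we get $\lambda_1-2\sim(3\Lambda/(\sigma^3q))^{4/3}W^{-4}$ and localization on the scale $W^{2+o(1)}$.
\end{remark}

\begin{remark}
We do not treat real or non-Gaussian entries, nor the joint law of $\lambda_1,\lambda_2,\dots$. The centering $E_*$ is a quantile, which we compute to first order only.
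\end{remark}

Our method comes from the work of Chen, Deya, Ouyang and Tindel \cite{CDOT} on the critical parabolic Anderson model. They express moments through an intersection local time, cut off its small scales, linearize what remains by compactness, and evaluate the linear functionals by Feynman--Kac asymptotics. The best constant in a Gagliardo--Nirenberg inequality then gives the critical time, and one well chosen linear functional gives the converse bound. We carry this scheme over to \eqref{eq:model} as follows.

\smallskip\noindent
(a) The bijection of Chapuy, F\'eray and Fusy \cite{CFF} turns the genus $g$ part of $\be\tr H^{2n}$ into the $g$-th moment of the triple intersection local time of a tree-indexed walk. Such moments already occur in Chapuy's enumeration of maps \cite{Cha}. The scheme of \cite{CDOT} applies to them, although the Feynman--Kac equation is now quadratic.

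\smallskip\noindent
(b) Ordinary moments cannot detect the tail in Contribution \ref{c1}. When $d=2$, the weight $e^{n\ep}$ balances that tail only at the critical order $n=c_*W^2$, which plays the role of the critical time of \cite{CDOT}. When $d=3$, the product has no interior maximum. We therefore use Chebyshev polynomials, as in \cite{FS,LZ1,So}, and estimate each genus with a tree of a different size.

\smallskip\noindent
(c) Chebyshev polynomials of $H$ spread diffusively, as in \cite{EK}. This reduces $\lambda_1$ to a maximum over independent cubes. Ehrhard's inequality then allows us to differentiate the logarithmic tail asymptotics. For other uses of this concavity property see \cite{YC,PV}.

\smallskip
Section \ref{sec:maps} contains the moment formulas and Section \ref{sec:ilt} the analysis of the intersection local time. Contributions \ref{c1} and \ref{c2} are proved in Sections \ref{sec:dos} and \ref{sec:top}.

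\begin{notation}
We write $\bp,\be$ for the matrix and $\PP,\E$ for trees. Set $Sf(a)=\sum_{a'}s(a')f(a+a')$, and
\[
r=\lfloor \xi(\log\xi)^{-1/(6-d)}\rfloor,\qquad b=Mr^{-4\beta}.
\]
Thus $b\sim\log r\sim\log\xi$ and $Nr^{-6}=b(L/r)^d$. A side $L$ is \emph{admissible} if it satisfies \eqref{eq:regime} for some fixed $\delta$. A quantity is \emph{negligible} if it is $O(r^{-A})$ for every $A$. Constants $c,C$ may depend on $s$, $\delta$ and other fixed parameters.
\end{notation}

\begin{remark}\label{rk:laplace}
We use the following elementary observation three times. Let $\pi_b$ be measures on $[0,\infty)$, and let $\phi$ be upper semicontinuous with a unique maximum at $x_0$. Assume that $\limsup b^{-1}\log\pi_b(F)\le\sup_F\phi$ for compact $F$, and that $\limsup b^{-1}\log\pi_b([A,\infty))\to-\infty$ as $A\to\infty$. If the total mass is at least $e^{b(\phi(x_0)+o(1))}$, then every neighborhood of $x_0$ carries a fraction $1-o(1)$ of it.
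\end{remark}

\section{Elements of map enumeration}\label{sec:maps}

\subsection{Wick expansions}

A pairing $\pi$ of the sides of a $2n$-gon defines a rooted orientable map with one face, $n$ edges and $n+1-2g$ vertices, where $g=g(\pi)$ is its genus. Its amplitude is
\[
\mathcal A(\pi)=\sum_X\prod_{\text{edges }vv'}s(X_v-X_{v'}),
\]
where $X$ labels the vertices by points of $\T_L$ and the root has label $0$. Let $\mathcal M_{g,n}$ be the sum of the amplitudes in genus $g$. Wick's formula reads
\[
N^{-1}\be\tr H^{2n}=\sum_gM^{-2g}\mathcal M_{g,n}.
\]
Leaves of the map correspond to pairs of cyclically consecutive sides. Let $\cR_{g,n}$ be the part of $\mathcal M_{g,n}$ coming from maps without leaves.

We normalize the Chebyshev polynomials by $T_k(2\cos\vt)=2\cos k\vt$ and $U_k(2\cos\vt)=\sin((k+1)\vt)/\sin\vt$. Then $U_k(t)=\sum_D(-1)^{|D|}t^{k-2|D|}$, where $D$ runs over families of disjoint pairs $\{i,i+1\}$ in $\{1,\dots,k\}$. The same formula gives $T_k$ for $k\ge3$ if the pair $\{k,1\}$ is allowed. Contracting two consecutive factors $H$ produces $\be H^2=\mathrm{Id}$. Inclusion--exclusion thus gives the following rule.

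\smallskip\noindent
\textbf{(R)} \emph{The expectation of a product of entries of matrices $U_k(H)$ is the Wick expansion of the same product for the matrices $H^k$, restricted to pairings which never join two consecutive factors of the same power. In particular it is nonnegative. The same holds for $\tr T_k(H)$, $k\ge3$, with cyclically consecutive factors.}

\smallskip
We write $\tr_a$ for the trace over the block $a$.

\begin{lemma}\label{lem:wick}
We have $\be\tr T_2(H)=-N$. For $m\ge2$ and $g\ge1$,
\begin{gather}
N^{-1}\be\tr T_{2m}(H)=\sum_{g'\ge1}M^{-2g'}\cR_{g',m},\qquad
\mathcal M_{g,n}=\sum_{k=2}^n\binom{2n}{n-k}\cR_{g,k},\label{eq:prune}\\
\sum_a\sum_{\substack{i+j=m-1\\ i,j\ge1}}\be[\tr_aU_{2i}(H)\tr_aU_{2j}(H)]\le\frac{M}{s(0)}\,\be\tr T_{2m}(H).\label{eq:loop}
\end{gather}
\end{lemma}

\begin{proof}
Since $T_2=t^2-2$, the first claim is clear. The first identity in \eqref{eq:prune} follows from (R), because a tree has a leaf. For the second one, use $t^{2n}=\binom{2n}{n}+\sum_{k\ge1}\binom{2n}{n-k}T_{2k}(t)$ and compare powers of $M^{-2}$.

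The generating function of the $U_n$ gives $\frac{U_n(t)-U_n(t')}{t-t'}=\sum_{i+j=n-1}U_i(t)U_j(t')$. Gaussian integration by parts therefore yields
\[
\be\tr HU_n(H)=\frac1M\sum_{a,a'}s(a-a')\sum_{i+j=n-1}\be[\tr_aU_i(H)\tr_{a'}U_j(H)].
\]
Take $n=2m-1$. The terms with $i=0$ or $j=0$ add up to $2\be\tr U_{n-1}(H)$, and $tU_n-2U_{n-1}=T_{n+1}$. All other terms are nonnegative by (R). This proves \eqref{eq:loop}.
\end{proof}

\subsection{Feynman--Kac representation}

Under $\PP_{n,a}$, choose uniformly one of the $\Cat_n$ rooted plane trees with $n$ edges. Place the root at $a$, and give the edges independent increments with law $s$. This defines positions $X_v$ in $\T_L$ or in $\Z^d$. We omit $a$ when it is irrelevant, and set
\[
\ell(a)=\#\{v:X_v=a\},\qquad \ct=\sum_a\ell(a)^3 .
\]
We also set $\omega_n(k)=\binom{2n}{n-k}/\binom{2n}{n}=\prod_{i\le k}\frac{n-i+1}{n+i}$. This quantity decreases in $k\le n$, and
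\begin{equation}\label{eq:omega}
e^{-k^2/(n-k+1)}\le\omega_n(k)\le e^{-k^2/(n+k)}.
\end{equation}

\begin{proposition}\label{prop:fk}
For all $L,n,g\ge1$,
\begin{equation}\label{eq:fk}
\frac{\E_n\big[(\ct-9g\sqrt{(n+1)\ct})_+^g\big]}{12^g\,g!}\le(n+1)\sum_{k\le n}\omega_n(k)\cR_{g,k}\le\frac{\E_n[\ct^g]}{12^g\,g!}.
\end{equation}
\end{proposition}

\begin{proof}
Consider plane trees with $n$ edges, equipped with a permutation of their vertices having $n+1-2g$ cycles, all of odd length and each carrying a sign. By \cite[Theorem 5]{CFF}, these objects are in bijection with $2^{n+1}$ copies of the set of pairings of genus $g$. Moreover, the graph of the map is obtained from the tree by merging each cycle into one vertex. Summing over signs we get
\[
\mathcal M_{g,n}=4^{-g}\Cat_n\E_n[\mathcal C_g],
\]
where $\mathcal C_g$ counts the unsigned permutations of this type which preserve positions. By \eqref{eq:prune}, the middle term of \eqref{eq:fk} is $4^{-g}\E_n[\mathcal C_g]$.

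Let $c_g(k)$ count permutations of $k$ points with $k-2g$ cycles, all odd. Either the last point is fixed, or we can delete its two successors from its cycle. This gives the Harer--Zagier recursion $c_g(k+1)=c_g(k)+k(k-1)c_{g-1}(k-1)$. By induction $c_g(k)\le(k^3/3)^g/g!$, so the multinomial formula yields $\mathcal C_g\le(\ct/3)^g/g!$.

Conversely, choose $g$ disjoint $3$-cycles successively, each within one site. At each stage there are at least $\frac13\sum_a(\ell(a)-3g)_+^3$ choices. It remains to note that $(\ell-3g)_+^3\ge\ell^3-9g\ell^2$ and $\sum\ell^2\le\sqrt{(n+1)\ct}$.
\end{proof}

\section{The intersection local time}\label{sec:ilt}

\subsection{A variational inequality}

Let $\kappa$ be the best constant in the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:gn}
\int_{\R^d}|f|^3\le\kappa^3\Big(\int|\nabla f|^2\Big)^{d/4}\Big(\int f^2\Big)^{\beta}.
\end{equation}
The function $Q$ is unique \cite{Kw} and achieves equality \cite{We}. It decays exponentially, and $|\nabla Q|+|\nabla^2Q|\le CQ$. Its equation and Pohozaev's identity give
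\begin{equation}\label{eq:poho}
\int Q=q,\qquad\int Q^3=\frac{6q}{6-d},\qquad\int|\nabla Q|^2=\int\frac{(\Delta Q)^2}{Q}=\frac{dq}{6-d}.
\end{equation}
Define
\[
j_*=\frac{\sigma^4}{16}\,\kappa^{-24/d}\min_{0<\tau<1}\frac1{\tau^{(6-d)/d}(1-\tau)},\qquad \cu v=v^2+\frac{\sigma^2}2\Delta v .
\]
The minimum is attained at $\tau=1-d/6$. The functional in \eqref{eq:opt} below is a stationary analogue of the action of super-Brownian motion \cite{FGK}.

\begin{lemma}\label{lem:var}
(i) For $k>0$, the density $\varrho=k^dQ(k\,\cdot)/q$ satisfies
\begin{equation}\label{eq:opt}
y:=\int\varrho^3=\frac{6k^{2d}}{(6-d)q^2},\qquad
\frac{\sigma^4}{16}\int\frac{(\Delta\varrho)^2}{\varrho}=\frac{\sigma^4k^4}{16}\,\frac d{6-d}=j_*y^{2/d}.
\end{equation}
(ii) Let $y>0$ and $j'<j_*y^{2/d}$, and let $R$ be large enough. Every continuous probability density $\varrho$ on $\R^d/R\Z^d$ with $\int\varrho^3\ge y$ admits $v\in C^2$ such that $-\int\varrho\,\cu v>j'$.
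\end{lemma}

\begin{proof}
For a smooth nonconstant density write $\mathsf a=\int\varrho^2$, $\mathsf e=\int|\nabla\varrho|^2$ and $\mathsf y=\int\varrho^3$. Then $\mathsf y-\mathsf a^2=\int\varrho(\varrho-\mathsf a)^2>0$. Taking $v=t(\varrho-\mathsf a)$ and optimizing in $t$, we find
\begin{equation}\label{eq:test}
-\int\varrho\,\cu v=\frac{\sigma^4\mathsf e^2}{16(\mathsf y-\mathsf a^2)}.
\end{equation}
On $\R^d$, inequality \eqref{eq:gn} with $\tau=\mathsf a^2/\mathsf y$ bounds the right side below by $j_*\mathsf y^{2/d}$. For the densities in (i), \eqref{eq:gn} is an equality and $\tau=1-d/6$ by \eqref{eq:poho}. Hence this lower bound is attained, and \eqref{eq:poho} gives (i).

For (ii), let $\phi$ be an even mollifier. Jensen's inequality gives $\int\varrho\,\cu(v*\phi)\le\int(\varrho*\phi)\,\cu v$. After decreasing $y$ slightly, we may thus assume that $\varrho$ is smooth. Choose a compactly supported $\chi\ge0$, equal to $1$ on a cube of side $R-2\sqrt R$, such that
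\[
\sum_{z\in\Z^d}\chi(\cdot+Rz)^2=1,\qquad \sum_{z\in\Z^d}|\nabla\chi(\cdot+Rz)|^2\le C/R.
\]
Apply \eqref{eq:gn} to $\varrho\chi$ and average over translates of $\chi$. We get
\[
(1-CR^{-1/2})\,\mathsf y\le\kappa^3(\mathsf e+C\mathsf a/R)^{d/4}\mathsf a^\beta .
\]
Since $\mathsf a^2\le\mathsf y$, this forces $\mathsf e+C\mathsf a/R\ge cy^{1/d}\mathsf a$. So $\varrho$ satisfies \eqref{eq:gn} up to a factor tending to $1$ as $R\to\infty$, uniformly in $\varrho$. We conclude by \eqref{eq:test}.
\end{proof}

The main result of this section is a large deviation estimate for $\ct$.

\begin{theorem}\label{thm:ldp}
Let $L$ be admissible and $n\sim\nu br^4$ with $\nu>0$. For the walk on $\T_L$ and every $y>0$,
\[
\lim\frac1b\log\PP_n\big(\ct\ge y\,n^3r^{-2d}\big)=-\nu j_*y^{2/d}.
\]
\end{theorem}

Its proof occupies the next two subsections.

\subsection{Linear functionals}

For a bounded positive function $w$ and $n\ge0$, put
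\[
z_{n+1}(a)=2^{-2n-1}\Cat_n\,\E_{n,a}\prod_vw(X_v).
\]
The prefactor is of order $(n+1)^{-3/2}$. Cutting off the subtree of the first child gives
\begin{equation}\label{eq:rec}
z_1=\frac w2,\qquad z_k=\frac12\sum_{i+j=k}z_i\,Sz_j\quad(k\ge2).
\end{equation}
Moreover, there is a probability $\mu_a$ on $[0,\infty)$ such that
\begin{equation}\label{eq:spec}
z_{n+1}(a)=\frac{w(a)}2\int t^n\,\mu_a(dt).
\end{equation}
Indeed, consider the tree of finite paths $(a,a_1,\dots,a_i)$, and give the weight $\frac12\sqrt{s(a_{i+1}-a_i)w(a_{i+1})}$ to the edge which appends $a_{i+1}$. Closed walks of length $2n$ from the root encode labeled plane trees with $n$ edges. We can thus take for $\mu_a$ the spectral measure, at the root, of the square of the weighted adjacency operator.

\begin{lemma}\label{lem:up}
If $\|u\|_\infty\le1/2$ and $w=(1+u)(1-Su)$, then
\[
\E_{n,a}\prod_vw(X_v)\le C(1+\sqrt n\,\|u\|_\infty).
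\]
\end{lemma}

\begin{proof}
Consider the branching process in which a vertex at $a$ has the ordered list of children $a_1,\dots,a_k$ with probability
\[
\frac{1-Su(a)}2\prod_{i\le k}\frac{s(a_i-a)(1+u(a_i))}2 .
\]
Its total size $\mathcal S$ satisfies $z_k(a)=(1+u(a))\PP(\mathcal S=k)$. In particular $z_k(a)$ is bounded in $k$. By \eqref{eq:spec} it is then nonincreasing, whence $z_{n+1}(a)\le Cn^{-1}\PP(\mathcal S\ge n/2)$.

The offspring numbers are dominated by geometric variables of ratio $p=(1+\|u\|_\infty)/2$. Therefore
\[
\E e^{-\mathcal S/n}\ge\frac{1-\sqrt{1-4p(1-p)e^{-1/n}}}{2p}\ge1-C(\|u\|_\infty+n^{-1/2}).
\]
This gives $\PP(\mathcal S\ge n/2)\le C(\|u\|_\infty+n^{-1/2})$, as required.
\end{proof}

\begin{lemma}\label{lem:low}
Let $\varrho$ and $y$ be as in Lemma \ref{lem:var}(i), let $V$ be bounded and continuous, and let $n\sim\nu br^4$. For the walk on $\Z^d$,
\[
\liminf\frac1{\nu b}\log\sup_a\E_{n,a}\exp\Big(r^{-4}\sum_vV(X_v/r)\Big)\ge\int V\varrho-j_*y^{2/d}.
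\]
\end{lemma}

\begin{proof}
Call the right side $\zeta$. Fix $\eta>0$, and take $w(a)=\exp(r^{-4}(V(a/r)-\zeta+\eta))$. For a large integer $D$, let $k_0=Dr^4$ and
\[
Z=\sum_{k\le k_0}\Big(1-\frac k{k_0}\Big)z_k,\qquad Y=\sum_{k\le k_0}\frac k{k_0}z_k,\qquad\tilde w=\Big(1-\frac1{k_0}\Big)w.
\]
Since $(1-x)(1-x')\le(1-x-x')_++xx'$, relation \eqref{eq:rec} yields $\tilde w+Z\,SZ-2Z\le Y\,SY$. Divide by $Z\ge1/4$ and sum against $\rho(a)=\varrho(a/r)$. By the symmetry of $S$ and the arithmetic-geometric mean inequality,
\begin{align*}
4\|Y\|_\infty^2\sum\rho&\ge\sum\Big(\frac{\tilde w\rho}Z+Z\,S\rho-2\rho\Big)\\
&\ge2\sum(\sqrt{\tilde w}-1)\sqrt{\rho\,S\rho}-\sum(\sqrt{S\rho}-\sqrt\rho)^2 .
\end{align*}
Taylor's formula, dominated convergence and \eqref{eq:opt} show that the last expression is $r^{d-4}(\eta-1/D+o(1))$. For $D\ge4/\eta$ and large $r$ we obtain
\begin{equation}\label{eq:Ylow}
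\|Y\|_\infty\ge\sqrt\eta\,r^{-2}/3 .
\end{equation}

On the other hand, $z_k\le Ck^{-3/2}e^{Ck/r^4}$, so $\mu_a$ is supported in $[0,e^{C/r^4}]$. Put $p=\sup_a\mu_a([e^{-\eta/r^4},\infty))$. For $k\ge r^4$, relation \eqref{eq:spec} gives
\[
z_k\le e^{-\eta(k-r^4)/r^4}z_{r^4}+pe^{Ck/r^4}.
\]
Summing, we get $\|Y\|_\infty\le C_\eta D^{-1}r^{-2}+C_Dpr^4$. For $D$ large, \eqref{eq:Ylow} forces $p\ge cr^{-6}$. By \eqref{eq:spec} again, $\sup_a\E_{n,a}\prod_vw(X_v)\ge ce^{-\eta n/r^4}$ for $n\ge r^4$. Now let $\eta\to0$.
\end{proof}

Lemma \ref{lem:up} also provides the cutoff of small scales.

\begin{lemma}\label{lem:cut}
Consider the walk on any torus $\T_L$, and let $1\le k\le L^2$, $0<\eta<1$ and $t\ge1$. Outside an event of probability at most $C\sqrt nL^de^{-t}$,
\begin{equation}\label{eq:cut}
\|\ell-S^k\ell\|_\infty\le\eta\|\ell\|_\infty+C\eta^{-1}k^{2-d/2}t .
\end{equation}
Consequently, if $n\le L^4$,
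\begin{equation}\label{eq:crudetail}
\PP_n\big(\ct>Cn^{2\beta}t^{d/2}\big)\le C\sqrt nL^de^{-t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $s_k=S^k\delta_0$. Fourier inversion gives, for $1\le k\le2L^2$,
\begin{equation}\label{eq:heat}
\|s_k\|_\infty\le Ck^{-d/2},\qquad|s_k(a)-s_k(a')|\le C|a-a'|k^{-(d+1)/2}.
\end{equation}
Hence $G=\sum_{i<k}s_i$ satisfies $\|G\|_\infty\le C\log(2k)$ and $\|G\|_2^2=\sum_{i,j<k}s_{i+j}(0)\le Ck^{2-d/2}$. Here we use $d<4$.

Apply Lemma \ref{lem:up} to $u=\pm c\eta k^{d/2-2}G(\cdot-a)$, with $c$ small. As $\log(1+x)\ge x-x^2$ for $|x|\le1/2$, we have
\[
\sum_v\log w(X_v)\ge\pm c\eta k^{d/2-2}(\ell-S^k\ell)(a)-2\|u\|_2^2\|\ell\|_\infty .
\]
Markov's inequality and a union bound over $a$ and the sign give \eqref{eq:cut}.

For $t\le n$, take $\eta=1/2$ and $k=\lceil\sqrt{n/t}\,\rceil$. Since $\|S^k\ell\|_\infty\le Cnk^{-d/2}$, we get $\|\ell\|_\infty\le Cn^{1-d/4}t^{d/4}$. For $t>n$ this bound is trivial. Finally $\ct\le(n+1)\|\ell\|_\infty^2$, and $2\beta=3-d/2$.
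\end{proof}

\subsection{Proof of Theorem \ref{thm:ldp}}

Fix $y'<y$ and $j'<j_*(y')^{2/d}$. Let $R$ be an integer given by Lemma \ref{lem:var}(ii) for $y'$ and $j'$.

\step{Step 1: Folding.}
The contour of the tree is a simple walk conditioned on an event of probability at least $cn^{-3/2}$. The height therefore exceeds $r^{2+\delta}$ with negligible probability. By Hoeffding's inequality along each branch, the walk on $\Z^d$ has diameter less than $L$ outside a negligible event. In that case $\ct$ is the same on $\T_L$ and on $\Z^d$.

Projecting $\Z^d$ onto $\T_{Rr}$ can only increase $\ct$; this is the classical device of Donsker and Varadhan, see \cite{Ch}. For the upper bound we may thus work on $\T_{Rr}$. Define
\[
\varrho_n(x)=\frac{r^d}{n+1}\,\ell(\lfloor rx\rfloor),\qquad x\in\R^d/R\Z^d .
\]
It suffices to bound the probability that $\int\varrho_n^3\ge y'$.

\step{Step 2: Cutoff of small scales.}
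Fix $A>\nu j'$. Take $t=A'b$ in Lemma \ref{lem:cut}, with $A'$ so large that the exceptional probability is at most $e^{-Ab}$. The choice $k=r^2$, $\eta=1/2$ gives $\|\varrho_n\|_\infty\le C_1$. The choice $k=\lceil\tau r^2\rceil$, together with \eqref{eq:heat}, gives
\[
|\varrho_n(x)-\varrho_n(x')|\le2\eta C_1+C\eta^{-1}\tau^{2-d/2}+C\tau^{-(d+1)/2}(|x-x'|+1/r).
\]
Choosing first $\eta$ and then $\tau$ small, we obtain numbers $h_l>0$ with the following property. Let $\mathcal F_i$ be the set of densities bounded by $C_1$ such that, for all $l\le i$, $|\varrho(x)-\varrho(x')|\le1/l$ whenever $|x-x'|\le h_l$. Then $\PP_n(\varrho_n\notin\mathcal F_i)\le(i+1)e^{-Ab}$ for each fixed $i$ and all large $r$.

\step{Step 3: Linearization.}
Let $(v_l)$ be dense in $C^2(\R^d/R\Z^d)$. We claim that, for some $i$,
\begin{equation}\label{eq:cover}
\mathcal F_i\cap\Big\{\int\varrho^3\ge y'\Big\}\subset\bigcup_{l\le i}\Big\{-\int\varrho\,\cu v_l>j'\Big\}.
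\end{equation}
Otherwise, pick a counterexample for each $i$. By the Arzel\`a--Ascoli argument, a subsequence converges uniformly to a continuous density. This limit contradicts Lemma \ref{lem:var}(ii).

Apply Lemma \ref{lem:up} with $u(a)=r^{-2}v_l(a/r)$. Uniformly in $a$, we have $\log w(a)=-r^{-4}(\cu v_l(a/r)+o(1))$, and $\sqrt n\|u\|_\infty=O(\sqrt b)$. So $\varrho_n$ belongs to any given set on the right of \eqref{eq:cover} with probability at most $e^{-\nu b(j'+o(1))}$. This proves the upper bound.

\step{Step 4: Lower bound.}
Let $\mathcal Y=\ct r^{2d}/n^3$ and $\theta>0$. Use Lemma \ref{lem:low} with $V=\theta'\varrho^2/\|\varrho\|_3^2$, where $0<\theta'<\theta$. Then $\|V\|_{3/2}=\theta'$, and H\"older's inequality gives
\[
r^{-4}\sum_vV(X_v/r)\le(\theta'+o(1))\,\nu b\,\mathcal Y^{1/3}.
\]
Projection onto $\T_L$ increases $\mathcal Y$. Optimizing over $\varrho$ and $\theta'$, we obtain on $\T_L$
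\[
\liminf\frac1b\log\E_ne^{\theta\nu b\mathcal Y^{1/3}}\ge\nu\sup_{y>0}\big(\theta y^{1/3}-j_*y^{2/d}\big).
\]
The maximizer is unique, and it ranges over $(0,\infty)$ as $\theta$ does. Apply Remark \ref{rk:laplace} to the law of $\mathcal Y$ weighted by $e^{\theta\nu b\mathcal Y^{1/3}}$. Its hypotheses follow from Step 3 and \eqref{eq:crudetail}. Thus every neighborhood of a given $y>0$ has probability at least $e^{-b(\nu j_*y^{2/d}+o(1))}$, which finishes the proof.\qed

\section{Tail of the density of states}\label{sec:dos}

Let $\cn(x)$ be the number of eigenvalues of $H$ larger than $2+xr^{-4}$. Since $M(xr^{-4})^\beta=bx^\beta$, the next theorem contains Contribution \ref{c1}.

\begin{theorem}\label{thm:dos}
For admissible $L$ and every $x>0$,
\[
\be\,\cn(x)=(L/r)^de^{-b(I(x)+o(1))},\qquad\bp(\cn(x)\ge1)\ge e^{-b(I(x)+o(1))}.
\]
\end{theorem}

\subsection{Chebyshev moments}

Set
\[
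\cb_g(m)=M^{-2g}\sum_{k\le m}\cR_{g,k},\qquad\cb(m)=\sum_{g\ge1}\cb_g(m),\qquad\Phi(\mu)=\sup_{x\ge0}\big(2\mu\sqrt x-I(x)\big).
\]
As $\beta>1/2$, the supremum is attained only at the solution of $\mu=\sqrt x\,I'(x)$.

\begin{proposition}\label{prop:cheb}
Let $L$ be admissible and $m\sim\mu br^2$ with $\mu>0$. Then
\begin{equation}\label{eq:crude}
r^4\cb_g(m)\le\Big(C\,(b/g)^{4-d}(1+b/g)^{d/2}\Big)^g\quad\text{for all }g\ge1,
\end{equation}
and $r^4\cb(m)=e^{b(\Phi(\mu)+o(1))}$.
\end{proposition}

\begin{proof}
\textit{Step 1: A bound for all genera.}
By \eqref{eq:fk}, for every $n\ge m$,
\begin{equation}\label{eq:Bup}
\cb_g(m)\le\frac{\E_n[\ct^g]}{n\,\omega_n(m)\,(12M^2)^gg!}.
\end{equation}
We may assume $g\le m/2$, since otherwise $\cb_g(m)=0$. Take $n=\lceil m^2/g\rceil$. Then $2m\le n\le L^4$ and $\omega_n(m)\ge e^{-2g}$. Since $\log L=O(b)$, integrating \eqref{eq:crudetail} gives $\E_n[\ct^g]\le(Cn^{2\beta}(g+b)^{d/2})^g$. Inserting $M=br^{4\beta}$ and $1/n\le2^gr^{-4}$, we obtain \eqref{eq:crude}.

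\step{Step 2: Genera of order $b$.}
Let $g\sim\gamma b$ and $n\sim\nu br^4$. On $\{\ct\ge yn^3r^{-2d}\}$ we have $g\sqrt{n/\ct}=O(r^{d-4})\to0$. Theorem \ref{thm:ldp}, the bound \eqref{eq:crudetail} and Laplace's method then show that the three terms of \eqref{eq:fk}, multiplied by $M^{-2g}$, all equal $e^{b(f(\gamma,\nu)+o(1))}$. Here
\[
f(\gamma,\nu)=\sup_{y>0}\Big\{\gamma\log\frac{e\nu^3y}{12\gamma}-\nu j_*y^{2/d}\Big\}=\gamma\log\big(A_1\nu^{2\beta}\gamma^{2-2\beta}\big)
\]
for a constant $A_1$, and the maximizer satisfies $\nu j_*y^{2/d}=\gamma d/2$. By \eqref{eq:Bup} and \eqref{eq:omega},
\begin{equation}\label{eq:h}
\limsup\frac1b\log\big(r^4\cb_g(m)\big)\le h(\gamma,\mu):=\inf_{\nu>0}\Big\{f(\gamma,\nu)+\frac{\mu^2}\nu\Big\}=\gamma\log\big(A_2\mu^{4\beta}\gamma^{d-4}\big),
\end{equation}
where $A_2$ is a constant and the minimizer satisfies $\mu^2=2\beta\gamma\nu$.

\step{Step 3: Identification of the constant.}
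Let $x$ solve $\mu=\sqrt x\,I'(x)$. Set $\nu=I'(x)$ and $\gamma=I(x)/2$, and take $y$ from \eqref{eq:opt} with $k=2x^{1/4}/\sigma$. By \eqref{eq:constants}, $\nu=2\sqrt x\,q/k^d$ and $\gamma=2x\nu/(6-d)$. Therefore \eqref{eq:opt} yields
\[
\nu j_*y^{2/d}=\gamma d/2,\qquad\mu^2=2\beta\gamma\nu,\qquad\nu^3y=12\gamma .
\]
So $y$ and $\nu$ are the optimizers in Step 2, and $h(\gamma,\mu)=(4-d)\gamma=\Phi(\mu)$. The form of $h$ now gives
\[
h(\gamma',\mu)=(4-d)\gamma'\log(e\gamma/\gamma')\le\Phi(\mu)\qquad\text{for all }\gamma'>0.
\]
For small $\eta$, the genera $g\le\eta b$ and $g\ge b/\eta$ contribute at most $e^{b\Phi(\mu)}$ to $r^4\cb(m)$, by \eqref{eq:crude}. There are $O(b)$ other genera, and \eqref{eq:h} applies to them along subsequences. This proves the upper bound.

\step{Step 4: Lower bound.}
Keep $\gamma,\nu$ from Step 3, with $g\sim\gamma b$ and $n\sim\nu br^4$. Let $\pi_b$ give the mass $r^4\omega_n(k)M^{-2g}\cR_{g,k}$ to the point $k/(br^2)$. Its total mass is $e^{b(f(\gamma,\nu)+o(1))}$. By \eqref{eq:h}, the upper bound in Remark \ref{rk:laplace} holds with $\phi(\mu')=h(\gamma,\mu')-\mu'^2/\nu$. This function has its unique maximum $f(\gamma,\nu)$ at $\mu$. The tail condition follows from $\omega_n(k)\le e^{-k^2/4n}\omega_{5n}(k)$ and Step 2 applied to $5n$. Hence, for small $\eta>0$,
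\[
r^4\cb_g\big((\mu+\eta)br^2\big)\ge\exp\Big(b\big(f(\gamma,\nu)+(\mu-\eta)^2/\nu+o(1)\big)\Big).
\]
Since $\mu$ and $\eta$ are arbitrary and $\Phi$ is continuous, the lower bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dos}}

\step{Step 1: A positive test function.}
Let $p_k=(U_k/(k+1))^4$. Let $\alpha_j$ be the probability that four independent uniform variables on $\{-k,-k+2,\dots,k\}$ add up to $2j$. Then
\[
p_k=\alpha_0+\sum_{j=1}^{2k}\alpha_jT_{2j}=\sum_{j=0}^{2k}(\alpha_j-\alpha_{j+1})U_{2j}.
\]
We have $\alpha_j\le1/k$ and $0\le\alpha_j-\alpha_{j+1}\le k^{-2}$, while $\alpha_j\ge c_\eta/k$ for $j\le(2-\eta)k$. Also $\alpha_0-\alpha_1$ is the integral of $p_k$ against the semicircle law, which is $O(k^{-3})$. Lemma \ref{lem:wick} thus gives
\begin{equation}\label{eq:trp}
c_\eta k^{-1}\cb((2-\eta)k)\le N^{-1}\be\tr p_k(H)\le Ck^{-3}+k^{-1}\cb(2k).
\end{equation}
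Outside $[-2,2]$ we use, for $\vt\ge0$,
\begin{equation}\label{eq:growth}
c\,(1+k\vt)^{-4}e^{4k\vt}\le p_k(2\cosh\vt)\le e^{4k\vt}.
\end{equation}
Take $2k\sim\mu br^2$. Proposition \ref{prop:cheb} and \eqref{eq:growth} yield, locally uniformly in $x\ge0$,
\[
\be\tr p_k(H)=(L/r)^de^{b(\Phi(\mu)+o(1))},\qquad p_k(2+xr^{-4})=e^{b(2\mu\sqrt x+o(1))}.
\]
The polynomial $p_k$ is nonnegative and increases on $[2,\infty)$. Choosing $\mu=\sqrt x\,I'(x)$ gives the upper bound on $\be\cn(x)$. The same bound holds at the lower edge, since $-H$ has the law of $H$.

\step{Step 2: Lower bound for the mean.}
We first control the eigenvalues in or very near $[-2,2]$. Let $\bar p$ be the average of $p_i$ over $r^2\le i<2r^2$. Then $\bar p\ge1$ outside $[-2,2]$, and
\[
p_k(2\cos\vt)\le\min\{1,(r^2\sin\vt)^{-4}\}\le C\bar p(2\cos\vt).
\]
Indeed, all these $p_i$ are bounded below when $|\sin\vt|\le cr^{-2}$. Otherwise, $|\sin((i+1)\vt)|$ is bounded below for a positive proportion of the indices $i$. By \eqref{eq:trp} and $\Phi(0+)=0$, we have $\be\tr\bar p(H)\le(L/r)^de^{o(b)}$.

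Now define
\[
\pi_b=(r/L)^d\,\be\sum_ip_k(\lambda_i)\,\delta_{r^4(|\lambda_i|-2)_+}.
\]
The upper bound in Remark \ref{rk:laplace} holds with $\phi(x')=2\mu\sqrt{x'}-I(x')$. This follows from Step 1 away from zero, and from the bound on $\bar p$ near zero. The tail condition follows from $p_k(2\cosh\vt)\le Ce^{-k\vt}p_{2k}(2\cosh\vt)$. Thus $\pi_b$ concentrates at $x$, and for small $\eta>0$,
\[
\be\cn(x-\eta)\ge(L/r)^d\exp\Big(b\big(\Phi(\mu)-2\mu\sqrt{x+\eta}+o(1)\big)\Big).
\]
The continuity of $I$ gives the first assertion.

\step{Step 3: Second moment.}
Let $\tilde p=p_k-(\alpha_0-\alpha_1)$. By the Cauchy--Schwarz inequality, rule (R) and \eqref{eq:loop},
\[
\be(\tr\tilde p(H))^2\le L^d\sum_a\be(\tr_a\tilde p(H))^2\le CN^2k^{-4}\cb(4k+1).
\]
Hence $\be(\tr p_k(H))^2\le(L/r)^{2d}e^{b(\Phi(2\mu)+o(1))}$. Choosing now $2\mu=\sqrt x\,I'(x)$, we find
\[
\be\cn(x)^2\le(L/r)^{2d}e^{-b(I(x)+o(1))}.
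\]
We conclude with $\bp(\cn\ge1)\ge(\be\cn)^2/\be\cn^2$.\qed

\section{The largest eigenvalue}\label{sec:top}

Subsets of $\T_L$ are identified with the corresponding unions of blocks. For $\Gamma\subset\T_L$, let $\lambda_1(\Gamma)\le\lambda_1$ be the largest eigenvalue of the restriction of $H$ to $\Gamma$. If $\Gamma$ is a cube of side $K\le L/2$, its law depends neither on $L$ nor on the position of $\Gamma$. Let $\psi$ be a unit eigenvector for $\lambda_1$, and recall \eqref{eq:scales}.

\begin{theorem}\label{thm:gumbel}
Let $d\in\{2,3\}$ and assume \eqref{eq:regime}. Let $E_*$ be the $e^{-1}$-quantile of $\lambda_1$.

(i) We have $E_*=2+(1+o(1))\ep_*$, and $\bp(\theta_*(\lambda_1-E_*)\le t)\to\exp(-e^{-t})$ for all $t\in\R$.

(ii) For every $\alpha>0$, the minimum of $\|\one_{\Gamma^c}\psi\|$ over cubes $\Gamma\subset\T_L$ of side at most $\xi^{1+\alpha}$ tends to zero in probability.
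\end{theorem}

\subsection{Reduction to cubes}

\begin{lemma}\label{lem:far}
Let $L$ be admissible, $\alpha>0$ and $D=r^{1+\alpha/2}$. Then
\[
\sum_{k\le3r^2}\ \sum_{|a_x-a_y|\ge D}\be|U_k(H)_{xy}|^2
\]
is negligible.
\end{lemma}

\begin{proof}
By (R), the inner sum equals $N\sum_\pi M^{-2g(\pi)}\mathcal A_D(\pi)$. Here $\pi$ runs over certain maps with $k$ edges and at most two leaves, and $\mathcal A_D$ is the amplitude restricted to labelings which put two marked vertices at distance at least $D$. Keeping only the factors of a spanning tree, Hoeffding's inequality gives $\mathcal A_D(\pi)\le Ce^{-cr^{\alpha}}$.

In genus zero the map is a path. In positive genus, it is obtained from a map without leaves by successively attaching at most two paths and choosing a root. This can be done in at most $r^C$ ways, and it does not change $\mathcal A(\pi)$. By \eqref{eq:crude}, the genera $g>b^2$ contribute at most $r^C\sum_{g>b^2}(C/b)^g$, which is negligible.

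When $L=1$, all amplitudes equal one. Thus \eqref{eq:fk} with $L=1$ and $n=9r^4$ shows that there are at most $r^{Cg}$ maps of genus $g\ge1$ without leaves and with at most $3r^2$ edges. The genera $g\le b^2$ therefore contribute at most $\exp(Cb^3-cr^\alpha)$.
\end{proof}

Let $\mathcal G_K$ be the family of cubes of side $K$ whose lowest corner lies on a fixed grid with spacings between $K/8$ and $K/4$. It has $O((L/K)^d)$ members, and every rectangle with sides at most $K/2$ lies in one of them.

\begin{proposition}\label{prop:loc}
Let $L$ be admissible, $A,\alpha>0$ and $K=\lfloor r^{1+\alpha}\rfloor\le L/2$. Outside an event of negligible probability, the following holds. If $\lambda_1\ge2$ and $\|H\|\le2+Ar^{-4}$, there are a partition $(B_j)$ of $\T_L$ and cubes $\Gamma_j\in\mathcal G_K$ containing $B_j$, such that
\begin{equation}\label{eq:loc}
\sum_j\min\big\{1,r^4(\lambda_1-\lambda_1(\Gamma_j))\big\}^2\,\|\one_{B_j}\psi\|^2\le Cr^{-\alpha/2}.
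\end{equation}
In particular $\lambda_1\le\max_{\Gamma\in\mathcal G_K}\lambda_1(\Gamma)+Cr^{-4-\alpha/4}$.
\end{proposition}

\begin{proof}
Let $k=r^2$, and consider the Fej\'er polynomial and its multiple
\[
F(t)=\frac{2-T_{2k+1}(t)}{(2k+1)^2(2-t)}=\Big(\frac{U_k(t)+U_{k-1}(t)}{2k+1}\Big)^2,\qquad G(t)=(\lambda_1-t)F(t).
\]
Our assumptions imply $F(\lambda_1)\ge1$, $\|F(H)\|\le C$ and $\|G(H)\|\le Cr^{-4}$. The $U_i$ are orthonormal for the semicircle law, so $F$ and $G$ have bounded coefficients in this basis. By Lemma \ref{lem:far} and Markov's inequality, outside a negligible event both $F(H)$ and $G(H)$ are within negligible norm of matrices of range $D=r^{1+\alpha/2}$.

Partition $\T_L$ into rectangles $B_j$ with sides between $K/8$ and $K/4$. Let $\partial B_j$ be the set of points within distance $D$ of both $B_j$ and its complement. Averaging over translations, we can choose the partition so that $\sum_j\|\one_{\partial B_j}\psi\|^2\le CD/K$. A matrix $X$ of range $D$ satisfies $[X,\one_{B_j}]=[X,\one_{B_j}]\one_{\partial B_j}$, and hence
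\[
\sum_j\|[X,\one_{B_j}]\psi\|^2\le C\|X\|^2r^{-\alpha/2}.
\]

Choose $\Gamma_j$ containing the $D$-neighborhood of $B_j$, and set $\phi_j=F(\lambda_1)^{-1}\one_{\Gamma_j}F(H)\one_{B_j}\psi$. Since $G(H)\psi=0$, up to negligible errors we have
\[
\phi_j-\one_{B_j}\psi=\frac{[F(H),\one_{B_j}]\psi}{F(\lambda_1)},\qquad(\lambda_1-H)\phi_j=\frac{[G(H),\one_{B_j}]\psi}{F(\lambda_1)}.
\]
Consequently
\[
\sum_j\|\phi_j-\one_{B_j}\psi\|^2+r^8\sum_j\|(\lambda_1-H)\phi_j\|^2\le Cr^{-\alpha/2}.
\]
As $\phi_j$ is supported in $\Gamma_j$, we have $\|(\lambda_1-H)\phi_j\|\ge(\lambda_1-\lambda_1(\Gamma_j))\|\phi_j\|$. This proves \eqref{eq:loc}. The last claim follows from $\sum_j\|\one_{B_j}\psi\|^2=1$.
\end{proof}

\begin{proposition}\label{prop:cube}
For a cube $\Gamma$ of side $\lfloor r^{1+\alpha}\rfloor$, $\alpha>0$, put $P_\alpha(x)=\bp(\lambda_1(\Gamma)>2+xr^{-4})$. For every $x>0$,
\[
\limsup\frac1b\log P_\alpha(x)\le d\alpha-I(x).
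\]
If $I(x)>d\alpha$, the limit exists and equals $d\alpha-I(x)$.
\end{proposition}

\begin{proof}
Embed $\Gamma$ in a torus of twice its side. The upper bound then follows from Theorem \ref{thm:dos}.

Let $x'>x$. On the same torus, $\lambda_1>2+x'r^{-4}$ with probability at least $e^{-b(I(x')+o(1))}$. For $A$ large, the event $\|H\|>2+Ar^{-4}$ is much less likely. Proposition \ref{prop:loc} involves only $O(1)$ cubes here, so it gives $P_\alpha(x)\ge e^{-b(I(x')+o(1))}$.

Use this last bound with $0<\alpha'<\alpha$ in place of $\alpha$. The cube $\Gamma$ contains $e^{b(d\alpha-d\alpha'+o(1))}$ disjoint cubes of side $\lfloor r^{1+\alpha'}\rfloor$, and the corresponding submatrices are independent. If $I(x)>d\alpha$, we deduce
\[
\liminf b^{-1}\log P_\alpha(x)\ge d(\alpha-\alpha')-I(x').
\]
Now let $\alpha'\to0$ and $x'\to x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gumbel}}

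It suffices to argue along subsequences on which $\log L/\log r\to1+\alpha_0$, where $\alpha_0>0$. Let $I(x_0)=d\alpha_0$. Then $\ep_*\sim x_0r^{-4}$ and $\theta_*\sim I'(x_0)br^4$. Fix $0<\alpha<\alpha_0$ and $K=\lfloor r^{1+\alpha}\rfloor$. Pack $J=\lfloor L/K\rfloor^d$ adjacent disjoint cubes of side $K$ into $\T_L$, and call them the main cubes.

\step{Step 1: Differentiating the tail.}
Let $\Psi$ be the standard normal distribution function. Ehrhard's inequality \cite{Eh} implies that $t\mapsto\Psi^{-1}(\bp(f\le t))$ is concave whenever $f$ is a convex function of a Gaussian vector. Since $\lambda_1(\Gamma)$ is convex in $H$, the function
\[
\varphi_b(x)=b^{-1/2}\Psi^{-1}(1-P_\alpha(x))
\]
is concave. It is finite, hence continuous. By Proposition \ref{prop:cube}, it converges near $x_0$ to $\varphi(x)=\sqrt{2(I(x)-d\alpha)}$.

Choose $x_b$ with $JP_\alpha(x_b)=1$. The same proposition shows that $x_b\to x_0$. Concavity and the differentiability of $\varphi$ give, for fixed $t$,
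\[
\varphi_b(x_b)\to\varphi(x_0),\qquad b\big(\varphi_b(x_b+t/b)-\varphi_b(x_b)\big)\to t\varphi'(x_0).
\]
We now use $1-\Psi(z)\sim e^{-z^2/2}/(z\sqrt{2\pi})$ and $\varphi\varphi'=I'$, which yield
\[
JP_\alpha(x_b+t/b)\longrightarrow e^{-I'(x_0)t}.
\]
The main cubes are independent. Hence the points $\theta_*(\lambda_1(\Gamma)-2-x_br^{-4})$, indexed by the main cubes, converge to a Poisson process with intensity $e^{-t}dt$. Let $\Gamma_*$ achieve their maximum. This maximum is asymptotically Gumbel. Moreover, with probability tending to one, $\lambda_1(\Gamma_*)$ exceeds the value of every other main cube by at least $b^{-2}r^{-4}$.

\step{Step 2: Boundaries of the main cubes.}
Let $K'=\lfloor r^{1+\alpha/2}\rfloor$. At most $C(L/K')^d(K'/K+K/L)$ members of $\mathcal G_{K'}$ fail to lie in a main cube. By Proposition \ref{prop:cube}, the probability that one of them has an eigenvalue above $2+xr^{-4}$ is at most
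\[
\exp\Big(b\big(I(x_0)-I(x)-\min\{\alpha/2,\alpha_0-\alpha\}+o(1)\big)\Big).
\]
This tends to zero for some $x<x_0$. Together with Step 1, it shows that with probability tending to one,
\begin{equation}\label{eq:gap}
\lambda_1(\Gamma)\le\lambda_1(\Gamma_*)-b^{-2}r^{-4}\qquad\text{for all }\Gamma\in\mathcal G_{K'}\text{ with }\Gamma\not\subset\Gamma_*.
\end{equation}

\step{Step 3: Conclusion.}
With probability tending to one, we have $\lambda_1\ge2$ by Step 1, and $\|H\|\le2+2x_0r^{-4}$ by Theorem \ref{thm:dos}. Proposition \ref{prop:loc}, applied with $K'$, and \eqref{eq:gap} then give
\[
0\le\lambda_1-\lambda_1(\Gamma_*)\le Cr^{-4-\alpha/8}=o(1/\theta_*).
\]
Thus $\theta_*(\lambda_1-2-x_br^{-4})$ converges to the standard Gumbel law. In particular $\theta_*(E_*-2-x_br^{-4})\to0$, which proves (i).

Finally, if a set $B_j$ in \eqref{eq:loc} meets the complement of $\Gamma_*$, then $\Gamma_j\not\subset\Gamma_*$. So \eqref{eq:loc} and \eqref{eq:gap} yield
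\[
\|\one_{\Gamma_*^c}\psi\|^2\le Cb^4r^{-\alpha/4}\longrightarrow0.
\]
Since $K\le\xi^{1+\alpha}$ and $\alpha$ can be taken arbitrarily small, (ii) follows.\qed

\end{document}
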